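# Power-law curvature of the limit shape in last-passage percolation with general weights

Claude

*Autonomous unpublished manuscript*

**Abstract.** For planar last-passage percolation with arbitrary i.i.d. weights having an exponential moment, we prove that outside the percolation cone the shape function falls below its tangents at a power-law rate. Consequently, in every such direction, geodesics of length $N$ wander by at most $N^{1-\alpha}$ and the passage time has variance at least $N^{\alpha}$, for some $\alpha>0$. For weights with a bounded density we deduce that the geodesic tree is locally independent of the initial condition, in polynomially large boxes for almost every direction.

## 1. Results

Let $(\omega_z)_{z\in\mathbb Z^2}$ be i.i.d. with $\mathbb E e^{\lambda|\omega_0|}<\infty$ for some $\lambda>0$. Write $z=(t,x)$ and call $t$ time. A path takes steps $(1,0)$ and $(1,1)$; this is the usual corner growth model in the coordinates $(i+j,i)$. The weight $\omega(\gamma)$ of a path is the sum over its vertices except the last, and $G(z,z')$ is the largest weight of a path from $z$ to $z'$. Put
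$$f_T(x)=\mathbb E\,G(0,(T,x)),\qquad g(v)=\lim_{T\to\infty} f_T(\lfloor Tv\rfloor)/T .$$
The shape function $g$ is concave and continuous on $[0,1]$ [M], and $g\le\omega_*:=\operatorname{ess\,sup}\omega_0$. The set $\{g=\omega_*\}$ is the *percolation cone* [DL]. It is empty unless $\mathbb P(\omega_0=\omega_*)$ is at least the oriented site percolation threshold [JRS1, §2.3]. In particular it is empty for continuous weights.

**Theorem 1.** Let $K\subset(0,1)$ be compact, with $g<\omega_*$ on $K$. There are $\kappa\in[1,\infty)$ and $c>0$ such that, for every $v\in K$ and every supergradient $b$ of $g$ at $v$,
$$g(u)\le g(v)+b(u-v)-c|u-v|^\kappa\qquad(0\le u\le1).$$

**Theorem 2.** For such $K$ there is $\alpha>0$ such that the following hold for all large $N$ and $x/N\in K$.

1. With probability at least $1-e^{-N^\alpha}$, every geodesic from $0$ to $(N,x)$ stays within $N^{1-\alpha}$ of the straight segment.
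2. $\operatorname{Var}G(0,(N,x))\ge N^\alpha$.

For the third result we use the differentiability of $g$ on $(0,1)$, proved in [JRS1]. Fix $v\in(0,1)$ and $0<a\le2/5$. Call $h:\mathbb Z\to[-\infty,\infty)$ *admissible* if

- $h(x)\le g'(v)x+N^{1-a}$ for all $|x|\le 2N$, and
- $h(x_0)\ge g'(v)x_0-N^{1-a}$ for some $|x_0|\le N^{1-a}$.

This includes the point source, the flat profile of slope $g'(v)$, and typical finite-variance random walks of that slope. An *$h$-geodesic* to $z$ maximizes $h(x)+\omega(\gamma)$ over $x$ and paths $\gamma$ from $(0,x)$ to $z$. Call $z$ *ambiguous* if the $h$-geodesics to $z$, over all admissible $h$, do not all have the same last step. In a box with no ambiguous vertex, all admissible initial conditions have the same geodesic tree.

**Theorem 3.** Suppose $\omega_0$ has a bounded density. There are $\alpha,C>0$ such that, for all large $N$ and all $z$ within $N^{1/2}$ of $(N,Nv)$,
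$$\mathbb P(z\text{ is ambiguous})\le C\big[g'(v-3N^{-\alpha})-g'(v+3N^{-\alpha})+N^{-\alpha}\big].$$
Hence, with probability tending to one, the trees agree in a box around $(N,Nv)$ whose side tends to infinity. For almost every $v$ the side can be taken to be $N^{\alpha/3}$.

### Previous work

Busani and Ferrari [BF] proved local agreement of geodesic trees for exponential weights, on the sharp scale $N^{2/3}$, using the explicit stationary model. For general weights, the quantitative theory of geodesics has rested on unproved curvature hypotheses since Newman [N] and Newman–Piza [NP]. To my knowledge, the best unconditional variance lower bound in a prescribed direction was of order $\log N$ ([NP] for first passage, [BC] for last passage).

In 2026, OpenAI [O] released proofs of strict convexity and differentiability for exponential first-passage percolation. Janjigian, Rassoul-Agha and Seppäläinen proved differentiability for general last-passage weights [JRS1], and announced a forthcoming adaptation of [O] giving strict concavity [JRS2, Remark 3.3]. They also mention an improvement of the first-passage results, which I have not seen.

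The statements in [O, JRS1, JRS2] are qualitative and give no modulus of concavity. Theorem 1 proves strict concavity independently of them, with the power-law modulus needed to obtain exponents. Our $\kappa$ is large and depends on $K$ and the weight law. We do not obtain the conjectured value $\kappa=2$, nor the sharp scale of [BF].

### Idea of the proof

Suppose $g$ is nearly affine on an interval, and subtract that affine function from all path weights. Let $U_j$ be, roughly, the typical best gain in a box of width $2^j$. Concentration gives $U_j\lesssim2^{j/2}$.

Long geodesics in two nearly flat directions lose almost nothing. Being Lipschitz, they are nearly straight on most scales, as in quantitative differentiation [J]. We use their straight pieces as roads for collecting gains, and prove two facts.

- If $U$ has grown by a large factor over $k$ scales, it grows by a much larger factor over the next $60k$. Iteration drives $k$ down to a constant.
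- Once $k$ is constant, gains can be collected at an almost linear rate, which contradicts concentration.

Roads joined at crossings, and independent parallel trials, also appear in [O]. The main new tool is Lemma 15, which steers a path through order $k$ scales at a probability cost of only $e^{-o(k)}$.

## 2. Standard estimates

**Lemma 4.**

1. $f_T$ is concave, and $f_T(x)\le Tg(x/T)$.
2. Over paths with $T$ steps from $0$, we have $\mathbb E\max_\gamma\sum_{z\in\gamma}(|\omega_z|-B)^+\le C'Te^{-\lambda B/2}$, with $C'$ depending on the law. So truncating the weights to $[-B,B]$ changes $g$ and $f_T/T$ by at most $C'e^{-\lambda B/2}$.
3. If $|\omega_0|\le B$, then
$$\mathbb P\big(|G(0,(T,x))-f_T(x)|>s\big)\le2e^{-s^2/(2B^2T)},\qquad f_T(x)\ge Tg(x/T)-B\sqrt{2T\log(T+1)} .$$

*Proof.* (1) Geodesics from $(0,0)$ to $(T,x+1)$ and from $(0,1)$ to $(T,x)$ meet. Exchanging their tails gives $f_T(x+1)+f_T(x-1)\le2f_T(x)$. The second claim is superadditivity.

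(2) At most $(CT/k)^{2k}$ sets of $k$ vertices lie on a common such path. If vertices are marked independently with probability $q$, the largest number of marks on a path therefore has mean at most $\sum_k\min\{1,(CT\sqrt q/k)^{2k}\}\le CT\sqrt q$. Mark the vertices with $|\omega_z|>s$ and integrate over $s>B$.

(3) The first bound is Azuma's inequality over time slices. For the second, in the spirit of [A], cut a path to $(rT,rx)$ into $r$ blocks of duration $T$. There are at most $(T+1)^r$ choices of block endpoints. For each choice, the sum of the block passage times has mean at most $rf_T(x)$ by (1), and is sub-Gaussian with variance proxy $rTB^2$. Bound the expected maximum and let $r\to\infty$. ∎

Sections 3–7 prove the following.

**Proposition 5.** For $K$ as in Theorem 1 there is $\varepsilon_0>0$ such that, for all large $n$, all $v\in K$ and all $\delta\ge2^{-\varepsilon_0n}$ with $v\pm\delta\in[0,1]$,
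$$2g(v)-g(v-\delta)-g(v+\delta)>2^{-n}.$$

This implies Theorem 1. Let $I(u)=g(v)+b(u-v)-g(u)\ge0$. Apply the proposition on a compact neighbourhood of $K$, at the points $v\pm\delta$. It gives $I(v\pm2\delta)\ge\frac12\delta^{1/\varepsilon_0}$ for small $\delta$. Convexity of $I$ handles larger distances.

## 3. Straight scales and gains

Assume that the inequality of Proposition 5 fails for some $n,v,\delta$.

**Constants.** Through Section 7, $C$ and $c$ denote positive *absolute* constants. The other parameters are chosen in this order:

1. $A$ and $c_*$, in Lemma 13;
2. $d$, $\varepsilon$ and $k_1$, in Lemma 15 and Proposition 16;
3. a large even integer $m\ge d+20$, in Proposition 17, and $\eta=2^{-2m-20}$;
4. $\varepsilon_0\le10^{-5}$, and finally $n$.

The integer $k$ is always at least $k_1$, which exceeds any absolute constant we need.

Truncate the weights to $[-B,B]$, with $B=O(n)$ chosen so that $g$ changes by at most $2^{-n-2}$. From now on we work in the truncated model, where the second difference is at most $2^{1-n}$. Choose a linear $\ell$ with $\ell(1,u)\ge g(u)$ for all $u$ and equality at $v$. Then $\ell(1,u)-g(u)\le2^{1-n}$ for $|u-v|\le\delta$. Define
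$$S(\gamma)=\omega(\gamma)-\ell(\text{displacement of }\gamma),\qquad Y(t,x)=x-vt .$$
A single step has $|S|\le B_0$, where $1\le B_0=O(n)$ with constant depending only on $K$ and the law. The *gain*, *loss* and *oscillation* of a path are the maxima of $S$, $-S$ and $|S|$ over its subpaths.

A *strip* is a set $\{y<Y<y+w\}$ with $w\ge2$. A *$+$ crossing* of it is a path that starts in $\{Y\le y\}$, ends in $\{Y\ge y+w\}$, and has all other vertices, its *interior*, in the strip. A *$-$ crossing* goes the other way. The *duration* of a crossing is its number of interior vertices, which is at least $w-1$. Its gain, loss and oscillation refer to its interior.

**Lemma 6.** Consider a $+$ crossing and a $-$ crossing of two strips of equal width whose positions differ by less than $1$. If their interiors share a time, the crossings share a vertex.

*Proof.* The difference of their positions is an integer that changes by at most one per step. It is less than $1$ just before their first common interior time, and greater than $-1$ just after the last. ∎

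### The descent

We describe the construction for the sign $+$. The sign $-$ is symmetric, and we add superscripts $\pm$ when both are needed.

Let $T_n=\lceil2^{n+1}/\delta\rceil$. A geodesic from $0$ to $(T_n,\lceil vT_n+2^n\rceil)$ contains a crossing of $\{0<Y<2^n\}$, called the *root*. By Lemma 4 and a union bound over pairs of points, with probability at least $1/2$ the geodesic has $S\ge-2^{0.55n}$ and gain at most $2^{0.55n}$. In that case the root has oscillation at most $2^{0.6n}$.

A *level-$l$ strip* is a dyadic substrip of width $2^l$. We construct families $\mathcal N_l$ of $N_l$ *nodes*, and numbers $T_l$, starting with the root. Suppose $l>2m$ and $\mathcal N_l$ consists of crossings of distinct level-$l$ strips, with durations at most $2T_l$ and mean duration at most $T_l$. Call a node *fast* if it contains a $+$ crossing of a level-$(l-m)$ strip with duration at most $(1-\eta)2^{-m}T_l$.

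- **Jump.** If at least $\eta N_l$ nodes are fast, choose one such subcrossing in each. These form $\mathcal N_{l-m}$. They also serve as nodes at the intermediate levels, each assigned to the strip containing it. Set $T_{l'}=(1-\eta)2^{l'-l}T_l$ for $l-m\le l'<l$, and continue from level $l-m$.
- **Straight level.** Otherwise call $l$ *straight*. Each node has two children: the first crossing of its lower half-strip and the last crossing of its upper half-strip. Discard children of duration greater than $T_l$. The rest form $\mathcal N_{l-1}$. Set $T_{l-1}=T_l/2$.

Both steps preserve the conditions on durations. Stop on reaching a level at most $2m$, and define the remaining $T_l$, down to $l=0$, by halving. The nodes form a tree with $N_{l-1}\le2N_l$. The nodes of one level occur in time in the order of their strips.

Call a crossing of a level-$l$ strip *straight* if its duration is at least $0.99\,T_l$ and its $Y$-coordinate stays within $3\cdot2^{l-m}$ of the line of slope $2^l/T_l$ that enters the strip at the crossing's first interior time.

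**Lemma 7.** We have $2\le T_{l+1}/T_l\le2.01$ and $2^{l-1}\le T_l\le3\cdot2^l/\delta$. At most $2m+1+m\eta^{-1}\log(6/\delta)$ levels are not straight. At a straight level, at least $99\%$ of the nodes are straight, and $N_{l-1}\ge1.99N_l$.

*Proof.* The ratio $T_l/2^l$ starts at most $3/\delta$ and changes only in jumps, by the factor $1-\eta$. After a jump it is at least $1/2$, because a crossing has duration at least $2^l-1$. This proves the first two assertions.

Let $l$ be straight and put $\tau=2^{-m}T_l$. A node that is not fast has duration greater than $(1-\eta)T_l$. Since the mean duration is at most $T_l$, at most $2\sqrt\eta N_l$ nodes have duration greater than $(1+\sqrt\eta)T_l$.

Consider any of the at least $(1-3\sqrt\eta)N_l$ nodes that are neither fast nor this long. It has exactly one $+$ crossing of each of its $2^m$ substrips, since there is no time for another. Number the substrips from $0$. The time not accounted for by the lower bounds $(1-\eta)\tau$ is at most $2\sqrt\eta\,2^m\tau<\tau/500$. So the crossing of substrip $q$ starts within $\tau/100$ of time $q\tau$, measured from the start of the node. Between the first passages across the two sides of substrip $q$, the path stays in substrips $q-1$ and $q$, since otherwise it would make a second $+$ crossing of substrip $q-1$. Hence the node is straight. Both of its children are kept. ∎

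Fix the most likely values of the jump levels and of all $N_l$, jointly with the oscillation bound for the root. This defines an event $\Omega$ with $\mathbb P(\Omega)\ge2^{1-2n^2}$. From now on $T_l^\pm$, $N_l^\pm$ and the straight levels are **deterministic**.

Call $j$ *good* if, for every $r\ge0$, at most $r/(100m)$ levels in $[j-r,j+r]$ fail to be straight for both signs. All levels within $m$ of a good level are straight. Since $N_{l-1}\ge\eta N_l$ in a jump, Lemma 7 gives, for good $j$,
$$N_{j+r}\le2^{-0.95r}N_j,\qquad\text{and hence } N_j\ge2^{0.7n}\text{ if }j\le n/4. \tag{1}$$

### Boxes and gains

Put $\bar T_j=\max(T_j^+,T_j^-)$. A *level-$j$ box* is the intersection of any strip of width $2^j$ with any half-open time interval of length $3\bar T_j$. Write $Q_j(z)$ for the one centred at $z$. Let $X(D)\ge0$ be the maximum of $S$ over paths inside $D$. Let $u_j$ be the least $u\ge0$ such that $\mathbb P(X(D)>u)\le1/2$ for all level-$j$ boxes $D$. Define
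$$U_n=\max(B_0,u_n),\qquad U_j=\max(B_0,\,u_j,\,2^{-3/4}U_{j+1}).$$
By this definition, and by Lemma 4 with a union bound,
$$U_j\le U_{j+1}\le2^{3/4}U_j,\qquad 1\le U_j\le2^{j/2+\varepsilon_0n}. \tag{2}$$
Call $j$ *active* if $U_{j+1}<2^{3/4}U_j$. In that case $U_j=\max(B_0,u_j)$.

**Lemma 8.** For a level-$j$ box $D$ and integers $r,s\ge1$ with $j+s\le n$,
$$\mathbb P(X(D)>U_{j+s})\le2^{-s},\qquad\mathbb P(X(D)>2rU_{j+s})\le2^{-rs},\qquad\mathbb Ee^{X(D)/(10U_j)}\le2 .$$

*Proof.* A level-$(j+s)$ box contains $2^s$ disjoint lattice translates of $D$. This gives the first bound.

The others follow from $\mathbb P(X>2ru)\le\mathbb P(X>u)^r$ for $u\ge B_0$. To prove this, let $\tau_0=-\infty$, and let $\tau_q$ be the first end time of a path in $D$ that starts at or after $\tau_{q-1}$ and has $S>u$. These are stopping times, so $\mathbb P(\tau_r<\infty)\le\mathbb P(X>u)^r$. If $\tau_r=\infty$, every path splits into at most $r$ pieces with $S\le u+B_0$. ∎

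## 4. Roads and ladders

Fix a sign. A *level-$l$ cell* is a level-$l$ strip intersected with a time interval $[qT_l,(q+3)T_l)$, $q\in\mathbb Z$. Assign a node with first interior time $t$ to the cell with $q=\lfloor t/T_l\rfloor$, which contains its interior. Given a parent's cell, a child in either half-strip has at most eight possible cells. We repeatedly use two facts.

- The cells of a rooted subtree with at most $s$ nodes can be chosen in at most $81^s$ ways.
- Distinct nodes of one level lie in disjoint strips, and the weights in disjoint strips are independent.

**Lemma 9.** There is $\Omega'\subset\Omega$ with $\mathbb P(\Omega')\ge2^{-2n^2}$ on which, for every good $j\le n/4$, the nodes of $\mathcal N_j$ have mean oscillation at most $CU_j$.

*Proof.* By the two facts, Lemma 8 and Chernoff's bound, outside an event of probability $(n+1)e^{-3n^2}$ we have on $\Omega$, for every $l$,
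$$\sum_{\gamma\in\mathcal N_l}\operatorname{gain}(\gamma)\le CU_l\Big(\sum_{l'\ge l}N_{l'}+n^2\Big).$$
The losses of a node's children sum to at most the node's loss plus its gain. To see this, join the two worst subpaths by the segment between them. Hence, by (1) and (2), the total oscillation at level $j$ is at most
$$2^{0.6n}+Cn^3U_n+C\sum_{r\ge0}2^{0.75r}U_j\,2^{-0.95r}N_j\le CU_jN_j .\qquad∎$$

**Lemma 10 (roads).** Let $l\le n/4$ be good and $20\le r\le m$. For each sign there are a deterministic line of slope $\pm2^l/T_l^\pm$ in the $(t,Y)$-plane and a deterministic time interval of length $T_l^\pm/2$ with the following property. With probability at least $c2^{-r}$, some path of oscillation at most $CU_l$ stays within $4\cdot2^{l-r}$ of the line throughout the interval.

*Proof.* On $\Omega'$, at least half of the level-$l$ nodes are straight and have oscillation at most $CU_l$. Let $q$ be the largest probability that a given cell contains the interior of such a crossing. By (1), these nodes span a subtree of size at most $3N_l$. Therefore $2^{-2n^2}\le81^{3N_l}q^{N_l/2}$, and $q\ge c$. Now fix the starting time to within $2^{-r}T_l$, by pigeonholing. ∎

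Let $j<j'<J$. A *$(j,j')$-ladder with $s$ rungs* consists of a level-$J$ cell, strips $\Sigma_r$ of width $2^j$ and $\Sigma'_r$ of width $2^{j'}$ for $1\le r\le s$, and integer *marks* $t_1<t_1'<\dots<t_s<t_s'$.

The ladder is *realized* if its cell contains a path of oscillation at most $2^{4k}U_J$ with pairwise disjoint crossings, of the given sign, of $\Sigma_1,\Sigma'_1,\dots,\Sigma_s,\Sigma_s'$, such that:

- the interior of the crossing of $\Sigma_r$ covers the times $[t_r,t_r+T_j/2]$;
- the interior of the crossing of $\Sigma_r'$ covers the time $t'_r$.

**Lemma 11 (ladders).** Let $j<j'<J\le n/4$, with $j$ and $J$ good, $J-j'\ge15k$, $J-j\le60k$ and $3\le d\le k$. For each sign there is a $(j,j')$-ladder with $s\ge2^{10k}$ rungs that is realized with probability at least $e^{-hs}$, where we may take

1. $h=C(j'-j)$ if $j'$ is good;
2. $h=C2^{-d/2}$ if $j'=j+1$.

*Proof.* Work on $\Omega'$. Delete the level-$J$ nodes of oscillation greater than $2^{4k}U_J$, with their descendants. By Lemma 9, at most $2^{-3k}N_J/10$ level-$J$ nodes are deleted. By (1), at each level $l\in[j,J]$ this deletes at most $2^{j-l}N_j/10\le N_l/10$ nodes. In each case we find a realized ladder in every surviving level-$J$ node, and count the possible collections of ladders.

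*Case 1.* Choose $P=\lceil2^{j-j'-1}N_j\rceil$ surviving straight level-$j$ nodes with distinct level-$j'$ ancestors. Each covers a time interval $[t,t+T_j/2]$, where the mark $t$ can be chosen among $C$ integers determined by its cell.

Within each level-$J$ node, divide the chosen nodes into consecutive groups of five. In each group, use the second node for $\Sigma_r$. For $\Sigma'_r$ use the level-$j'$ ancestor of the fourth node, with that node's mark. The other three nodes keep these crossings disjoint and inside the level-$J$ node.

There are at least $P/5-N_J$ rungs in total. The chosen nodes span a subtree of size at most
$$\sum_{r\ge0}\min(P,2^{-0.95r}N_j)\le C(j'-j)P .$$
So there are at most $e^{C(j'-j)P}$ possible collections.

*Case 2.* Put $P=N_j$. Use the surviving straight nodes of level $j+d$. There are at least $2^{-d-1}P$ of them. Record the starting time of each to within $T_j/100$, which takes $C2^d$ choices per node. In units $(T_j,2^j)$, each is then within $1/50$ of a known line of slope $\pm1$.

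In each block of eight consecutive level-$j$ substrips, use the second for $\Sigma_r$, and the strip formed by the fifth and sixth for $\Sigma'_r$. The known line determines valid marks. There are at least $P/16$ rungs in total. By (1), there are at most $\exp(Cd2^{-0.95d}P)$ possible collections.

*Conclusion.* In both cases, (1) gives $N_J\le2^{1-12k}P$. Discarding ladders with fewer than $2^{10k}$ rungs thus leaves at least $P/20$ rungs. Suppose every ladder with $s\ge2^{10k}$ rungs had probability below $e^{-hs}$. By independence, each remaining collection would be realized with probability at most $e^{-hP/20}$. Since $P\ge2^{0.4n}$, a union bound contradicts $\mathbb P(\Omega')\ge2^{-2n^2}$ once the absolute constant in $h$ is large enough. ∎

## 5. Joining paths

**Lemma 12 (switches).** Let $i\ge8k$, and let $l\le n/4$ be a good level in $[i-4k,i-3k]$. There are a lattice point $e\in Q_{l+4}(0)$ and an increasing event of probability at least $c$, determined by the weights in $Q_{l+4}(0)$, on which the following holds.

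The box $Q_{l+4}(0)$ contains closed lattice curves $\Gamma^{\rm in}$ and $\Gamma^{\rm out}$ that wind around $Q_{i-5k}(0)$ and $Q_{i-5k}(e)$ respectively. Every vertex of $\Gamma^{\rm in}$ is joined to every vertex of $\Gamma^{\rm out}$ by a path in this box with $S\ge-CU_l$.

*Proof.* Use the coordinates $(t/\bar T_l,Y/2^l)$ and the basis $\frac1{10}(T_l^\pm/\bar T_l,\pm1)$, whose determinant has absolute value at least $1/100$. In this basis, Lemma 10 with $r=20$ gives paths that follow segments of length five in either coordinate direction, with error less than $1/100$.

Place three lattice translates of each along the grid lines with coordinate $0,1,2$, each covering the range $[-1,3]$. Require only that the six paths exist and have loss at most $CU_l$. This event is increasing, and has probability at least $c$ by Harris's inequality.

By planarity, each path meets the three transversal paths, in order. Let $\Gamma^{\rm in}$ and $\Gamma^{\rm out}$ be the resulting boundaries of the grid squares $[0,1]^2$ and $[1,2]^2$. From any vertex of the first, at most two forward arcs lead to their common corner. From there, at most two arcs lead to any vertex of the second. Finally, translate so that $0$ and $e$ are lattice points nearest the centres of the two squares. ∎

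We use two kinds of pairs $(i,k)$. Each has a unit of gain $\Delta$ and a *port* at every lattice point $z$.

| Pair | Condition | $\Delta$ | Port at $z$ |
|---|---|---|---|
| coarse | $i\ge8k$ and $U_i\ge AU_{i-k}$ | $U_i/8$ | $Q_{i-5k}(z)$ |
| exact | $i=k\ge n/12500$ | $c_*U_i$ | $\{z\}$ |

A *link* from $z$ to $z'$ is a path from the port at $z$ to the port at $z'$ that has $S\ge-\Delta$ and fits in no level-$i$ box.

**Lemma 13 (prizes).** There are an absolute constant $A>1$, and $c_*\in(0,1/8]$ depending only on $K$ and the law, such that the following holds.

Let $(i,k)$ be coarse or exact, with $i\le n/4$ and $i+150k\le n$. Assume that $U_i=B_0$ or $u_{i+k}\ge U_i$. In the coarse case, assume also that $[i-4k,i-3k]$ contains a good level. Then there are

- a lattice point $e'\in Q_{i+2k}(0)$,
- an increasing event $\mathcal A$, determined by the weights in $Q_{i+2k}(0)$, with $p:=\mathbb P(\mathcal A)\ge2^{-30k}$,
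- an event $\mathcal G$ with $\mathbb P(\mathcal G)\ge1-2^{-2k}$,

with this property. Suppose that $\mathcal G$ and the translates $\mathcal A(z_1),\dots,\mathcal A(z_M)$ occur, and that there are links from $z_q+e'$ to $z_{q+1}$ for $q<M$. If these links and the boxes $Q_{i+2k}(z_q)$ lie in a box $D\subset Q_{i+150k}(0)$, then $X(D)\ge2M\Delta$.

*Proof.* If $u_{i+k}\ge U_i$, some level-$(i+k)$ box contains a path with $S\ge U_i/2\ge4\Delta$ with probability at least $1/2$. Call such a path a *prize*.

*Exact case.* That box has at most $2^{5k}$ vertices. Fix the most likely endpoints of a prize and translate them to $0$ and $e'$. Let $\mathcal A$ be the event that a path from $0$ to $e'$ inside $Q_{i+2k}(0)$ has $S\ge4\Delta$.

Suppose instead that $U_i=B_0$. One of the two steps has $\ell$-value at most $g(v)$. Since $g<\omega_*$ on $K$, this step has $S\ge s_0$ with probability at least $p_0$, where $s_0,p_0>0$ depend only on $K$ and the law. A run of $\lfloor k/\log_2(2/p_0)\rfloor$ such steps has probability at least $2^{-k}$. It has $S\ge4c_*B_0$ for small $c_*$, because $B_0=O(n)$ and $k\ge n/12500$. Use this run as the prize.

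In both situations, prizes and links concatenate exactly, and $\mathcal G$ can be the sure event.

*Coarse case.* Here $U_i>B_0$, so prizes exist as above. Cover the box by $2^{13k}$ ports and fix the most likely ports for the two endpoints. Translate them to the ports at $e$ and at some point $z$. Let $\mathcal A$ be the event that such a prize exists and that the switches of Lemma 12 occur at $0$ and at $z$. Put $e'=z+e$. Harris's inequality gives $p\ge c2^{-26k}\ge2^{-30k}$.

Let $\mathcal G$ be the event that every path in $Q_{i+150k}(0)$ that fits in a level-$(i-2k)$ box has $S\le800U_{i-k}$. Every such path lies in one of $2^{310k}$ fixed boxes of level $i-2k+1$. By Lemma 8, $\mathbb P(\mathcal G^c)\le2^{310k-400(k-1)}\le2^{-2k}$.

On $\mathcal G$, if $A>1600$, no prize or link fits in a level-$(i-2k)$ box. At each switch between a prize and a link, cut the arriving path at its last vertex on $\Gamma^{\rm in}$, and the departing path at its first vertex on $\Gamma^{\rm out}$. The discarded parts lie in the convex hulls of these curves. The cut vertices exist, and the two discarded parts of a path do not overlap, because otherwise that path would fit in a level-$(i-2k)$ box.

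Join the cut paths through the switches. Each switch costs at most $CU_{i-k}$, including the discarded parts. The result has $S\ge M(4\Delta-\Delta-CU_{i-k})$, which is at least $2M\Delta$ for a large absolute $A$. ∎

## 6. Steering at small entropy cost

The next lemma lets us impose parts of several conditioned environments at once, paying only for the parts used. It is based on the Knothe–Rosenblatt sequential coupling, as in [T].

Write each $\omega_z$ as a nondecreasing function of a uniform variable $\xi_z$. Let $\zeta$ be another i.i.d. uniform field.

**Lemma 14.** To each event $E$ of positive probability that depends on finitely many sites, one can assign a field $\xi^E=\xi^E(\zeta)\in E$ and numbers $h_E(z)\ge0$ with $\sum_zh_E(z)=\log(1/\mathbb P(E))$. The assignment commutes with translations and has the following property.

For any such events $E_1,\dots,E_q$ and deterministic sets $D_1,\dots,D_q$, there is a field $\xi^*$ with $\xi^*\ge\xi^{E_r}$ on $D_r$ for every $r$. Its law has relative entropy at most $\sum_r\sum_{z\in D_r}h_{E_r}(z)$ with respect to the i.i.d. law.

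*Proof.* Generate $\xi^E$ with law $\mathbb P(\cdot\mid E)$ in lexicographic order. At $z$, apply to $\zeta_z$ the quantile function of the conditional law given the earlier coordinates. Let $\rho^E_z$ be the density of that conditional law, and set
$$h_E(z)=\mathbb E\int_0^1\Phi(\rho_z^E),\qquad\Phi(x)=x\log x-x+1\ge0 .$$
The chain rule for entropy gives the stated sum.

Put $\xi_z^*=\max\{\xi_z^{E_r}:z\in D_r\}$, or $\xi^*_z=\zeta_z$ if there is no such $r$. Given the earlier noise, the distribution function of this maximum is the minimum of the corresponding distribution functions. Its density therefore equals one of their densities at almost every point. Since $\Phi\ge0$, its relative entropy is at most the sum of theirs. The chain rule and convexity of relative entropy finish the proof. ∎

Set $M_0=A^{480}$ and $M=\lceil M_0/c_*\rceil$. Call a coarse or exact pair $(i,k)$ *usable* if

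- $k\ge k_1$, $i+60k\le n/4$ and $i+150k\le n$, and
- at most $\varepsilon k$ levels in $[i-7k,i+60k]\cap[0,n]$ are not good.

**Lemma 15.** The constants $d,\varepsilon,k_1$ can be chosen, depending only on $M$, so that the following holds. Let $(i,k)$ be usable, with $U_{i+60k}\le M_0U_i$. There is a random lattice vector $y$, independent of the weights, such that:

1. the time coordinate of $y$ takes each value with probability at most $2/\bar T_{i+33k}$;
2. with probability at least $2^{-k/(4M)}$, averaged over $y$, there is a link from $0$ to $y$ inside $Q_{i+52k}(0)$.

*Proof.* We travel up through the scales and back down, changing roads at each scale. The cost of each change on the way up cancels, in expectation, against the corresponding change on the way down.

**Step 1: the ladders.** Choose good levels $j_L\in[i+33k,i+34k]$ and $J\in[i+50k,i+51k]$. Choose a good level $j_0\in[i-7k,i-6k]$ in the coarse case, or $j_0\le\varepsilon k$ in the exact case. Let $j_0<j_1<\dots<j_L$ list all good levels from $j_0$ to $j_L$, and put $j_{L+1}=j_L+1$. Note that $L\le41k$.

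For $0\le l\le L$, take a $(j_l,j_{l+1})$-ladder $\mathcal L_l$ from Lemma 11, with $s_l$ rungs and constant $h_l$. Use case 2 whenever $j_{l+1}=j_l+1$. Alternate the signs, giving $\mathcal L_L$ a sign with $T^\pm_{j_L}=\bar T_{j_L}$. Since at most $\varepsilon k$ levels are skipped,
$$\sum_lh_l\le Ck(2^{-d/2}+\varepsilon). \tag{3}$$

**Step 2: a random arrangement.** Use $2L+1$ translated copies, in the order
$$\mathcal L_0,\dots,\mathcal L_{L-1},\ \mathcal L_L,\ \mathcal L_{L-1},\dots,\mathcal L_0 .$$
Give each copy of $\mathcal L_l$ an independent uniform index $r\in\{1,\dots,s_l\}$, read cyclically. Its entry and exit strips are as follows.

| Copy | Entry | Exit |
|---|---|---|
| ascending | $\Sigma_r$ | $\Sigma'_r$ |
| middle | $\Sigma_r$ | $\Sigma_{r+1}$ |
| descending | $\Sigma'_r$ | $\Sigma_{r+1}$ |

Each junction between consecutive copies pairs a primed strip of $\mathcal L_{l-1}$ with an unprimed strip of $\mathcal L_l$. Both have width $2^{j_l}$. Draw an independent uniform integer $o\in[0,T^\pm_{j_l}/2]$, with the sign of $\mathcal L_l$. Choose the relative lattice translation, by a fixed rule, so that the strips match to within $1/2$ and the primed mark equals the unprimed mark plus $o$.

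Let $\sigma$ denote all the indices and offsets. Call $\sigma$ *valid* if no middle or descending copy has $r=s_l$. It is invalid with probability at most $(L+1)2^{-10k}$.

**Step 3: cancellation.** Take $\zeta$ independent of $\sigma$. For each copy, let $E$ be the event that it is realized, and choose a realizing path in $\xi^E$ by a translation-covariant rule. Let $\pi(t)$ be the value of $S$ along that path up to time $t$, computed in its own environment $\xi^E$.

By Lemma 6, the two crossings at each junction meet. Exit one copy and enter the next at their first common vertex. Enter the first copy at the mark of its entry strip, and exit the last copy at the mark of its exit strip. For every $\sigma$, valid or not, define
$$Z=\sum_{\text{copies}}\big[\pi(\text{exit time})-\pi(\text{entry time})\big].$$

We claim that $\mathbb EZ=0$. Regroup the sum into two end terms and $2L$ junction terms. The end terms have opposite signs, and each is the value of $\pi$ for $\mathcal L_0$ at a uniform unprimed mark. So they cancel in expectation.

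At a junction of $\mathcal L_{l-1}$ and $\mathcal L_l$, consider the difference of the two values of $\pi$ at the meeting vertex. By translation invariance of $\zeta$, its conditional law given $\sigma$ depends only on the two rung indices and the offset. These are independent and uniform at both the ascending and the descending junction. The difference occurs with opposite signs at the two. This proves the claim.

We have $|Z|\le(2L+1)2^{4k}U_J$ and $U_J\le M_0U_i\le M\Delta$. So, for large $k_1$,
$$\mathbb E[Z\mid\sigma\text{ valid}]\ge-Ck^22^{-6k}M\Delta\ge-\Delta/2 . \tag{4}$$
From now on, condition on $\sigma$ being valid. Then each entry precedes the corresponding exit, so the pieces form a path.

**Step 4: entropy.** For a copy with index $r$, let $D$ be the time slab between its marks $t_{r-1}$ and $t_{r+2}$, reading out-of-range marks as $\mp\infty$. This slab contains the piece used. Each site belongs to the slabs of at most three indices. Apply Lemma 14. By (3), the relative entropy of $\xi^*$ given $\sigma$ has mean at most
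$$H:=Ck(2^{-d/2}+\varepsilon).$$
Choose $d,\varepsilon,k_1$ so that $H+1\le k/(200M^2)$ and $\varepsilon\le1/(20M)$. In the environment $\xi^*$, the concatenated path has $S\ge Z$.

**Step 5: from mean to probability.** Given $\sigma$, the path starts and ends in two deterministic *gates*, which are fixed-time segments of width $2^{j_0}$. It lies in the connected union of the $2L+1$ translated cells, which is contained in $Q_{i+52k}(z)$ for every $z$ in the first gate. It fits in no level-$i$ box, because it crosses a primed strip of $\mathcal L_L$.

In the original environment, let $W$ be the maximum of $S$ over all paths with these three properties. Put $\theta=2(H+1)/\Delta$. The entropy inequality $\log\mathbb E_Pe^F\ge\mathbb E_QF-H(Q|P)$, Jensen's inequality over $\sigma$, and (4) give $\mathbb Ee^{\theta W}\ge e^{-2H-1}$. Hence
$$\mathbb E[e^{\theta W};\,W\ge-\Delta]\ge e^{-2H-2}.$$
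Lemma 8 and $U_{i+53k}\le M\Delta$ give $\mathbb P(W>2rM\Delta)\le2^{-rk}$. Therefore $\mathbb Ee^{2\theta W}\le2e^{8M(H+1)}$. By Cauchy–Schwarz,
$$\mathbb P(W\ge-\Delta)\ge e^{-13M(H+1)}\ge2^{-k/(10M)} .$$

Choose a uniform lattice point in each gate, translate the first to $0$, and let $y$ be the second. In the coarse case the gates lie in the ports. In the exact case, specifying the endpoints costs a further factor $2^{-2j_0}\ge2^{-k/(10M)}$. This proves assertion 2.

Finally, given all other choices, the time coordinate of $y$ is an injective function of the offset at the entry to the middle copy. That offset is uniform on at least $\bar T_{j_L}/2$ values. This proves assertion 1. ∎

## 7. Proof of Proposition 5

**Proposition 16.** If $k_1$ is large enough in terms of $M$, every usable pair satisfies $U_{i+60k}>M_0U_i$.

*Proof.* Suppose not. Since $2^{3k/4}>M_0$, some level in $[i,i+k)$ is active. So $U_i=B_0$ or $u_{i+k}\ge U_i$, and Lemmas 13 and 15 both apply.

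Take independent copies $y_1,\dots,y_M$ of $y$. Put $z_1=y_1$ and $z_{q+1}=z_q+e'+y_{q+1}$. Let $F(\omega)$ be the probability, over the $y_q$, that all $\mathcal A(z_q)$ occur and that the $M$ corresponding translates of the link event in Lemma 15 occur. All these events are increasing, so Harris's inequality gives
$$\mathbb EF\ge p^M2^{-k/4}.$$

To bound $\mathbb EF^2$, take two independent sequences and ignore the links. Reveal the $2M$ positions one at a time. Call a position $z$ *fresh* if the time range of $Q_{i+2k}(z)$ misses the time ranges of all earlier ones. By Lemma 15(1), each position fails to be fresh with conditional probability at most $28M2^{-31k}\le p$. The events $\mathcal A(z)$ at fresh positions are independent. Hence
$$\mathbb EF^2\le\mathbb E\,p^{\#\text{fresh}}\le(2p)^{2M}.$$

Thus $\mathbb P(F>0)\ge2^{-k/2-2M}\ge2^{-k}$. On $\{F>0\}\cap\mathcal G$, Lemma 13 gives
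$$X(Q_{i+54k}(0))\ge2M\Delta>M_0U_i\ge U_{i+56k}.$$
This event has probability at least $2^{-k}-2^{-2k}>2^{-2k}$, which contradicts Lemma 8. ∎

**Proposition 17.** Fix $k\ge k_1$, and let $m$ be large enough in terms of $k$. There is no active level $j\le n/5$ such that $(j,k)$ is coarse and all levels in $[j-m,j+m]$ are good.

*Proof.* Suppose $j$ is such a level. Then $u_j=U_j$, so Lemma 13 applies with $i=j$ and $\Delta=U_j/8$. Put
$$M'=2^{110k},\qquad N'=2^{31k},\qquad D_0=\lceil\bar T_{j+3k}\rceil .$$

*Claim.* For each $1\le s\le N'$ there is a deterministic $y_s$ with time coordinate $sD_0$ such that a link from $0$ to $y_s$ exists inside $Q_{j+34k+2}(0)$ with probability $1-o(1)$. Here $o(1)\to0$ as $m\to\infty$, at a rate depending only on $k$.

Apply Lemma 10 with $l=j+m/2$, $r=m$ and a sign with $T_l^\pm=\bar T_l$. It gives a tube of half-width $2^{j-m/2+2}$. With probability at least $c2^{-m}$, the tube is traversed by a path of oscillation at most $CU_l\le C2^{3m/8}U_j$.

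The tube contains $R\ge2^{m/2-35k}$ consecutive sections of duration $sD_0$. Let $Z_1,\dots,Z_R$ be the maxima of $S$ over traversals of these sections. They are independent, and each section lies in a level-$(j+35k)$ box. For $\theta=2^{-27k}/(20U_j)$, Lemma 8 and (2) give $\mathbb Ee^{2\theta Z_q}\le2$. The number $\beta=\theta\Delta$ depends only on $k$, and
$$\mathbb Ee^{\theta Z_q}\le e^{-\beta}+\sqrt{2\,\mathbb P(Z_q\ge-\Delta)} .$$
So there is $p_k>0$, depending only on $k$, such that $\mathbb P(Z_q\ge-\Delta)\le p_k$ implies $\mathbb Ee^{\theta Z_q}\le e^{-\beta/2}$. If this held for every $q$, Chernoff's bound would give
$$c2^{-m}\le\exp\big(C2^{3m/8}-\beta2^{m/2-35k-1}\big),$$
which is false for large $m$.

Some section therefore has $\mathbb P(Z_q\ge-\Delta)>p_k$. Translate it to start at $0$, and let $y_s$ be a lattice point at its other end. It has $2^{m/2-5k-6}$ disjoint translates in the $x$-direction that run between the ports at $0$ and $y_s$. These are independent, which proves the claim.

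Now start at $z=0$. Inspect $\mathcal A(z+y_1),\dots,\mathcal A(z+y_{N'})$ in order. At the first success, say at $y_s$, replace $z$ by $z+y_s+e'$. Do this $M'$ times. Successive inspections use disjoint time slabs, so the procedure fails with probability at most $M'(1-p)^{N'}\le M'e^{-2^k}<1/10$.

The number of links it could require is bounded in terms of $k$. For large $m$, all of them exist with probability at least $9/10$. The whole construction lies in $Q_{j+145k}(0)$. By Lemma 13 and (2), with probability greater than $1/2$,
$$X(Q_{j+145k}(0))\ge2M'\Delta=2^{110k-2}U_j>2^{\frac34\cdot145k}U_j\ge u_{j+145k}.$$
This contradicts the definition of $u_{j+145k}$. ∎

**Completion of the proof.** Take $k_1$ to be a power of two, and put $k_2=2001k_1$. Choose $m\ge d+20$ as in Proposition 17 for $k=k_2$. None of the earlier constants depends on $m$.

Put $\varepsilon'=\min(\varepsilon/2007,\,1/(2m))$. Call $j$ *clean* if, for every $r\ge0$, at most $\varepsilon'r$ levels in $[j-r,j+r]$ are not good. By Lemma 7 and two applications of the Hardy–Littlewood maximal inequality on $\mathbb Z$, the number of levels that are not clean is at most
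$$\frac{Cm}{\varepsilon'}\Big(2m+1+\frac m\eta\log\frac6\delta\Big).$$
This is less than $n/100$ if $\varepsilon_0$ is small and $n$ is large. By (2), at most $0.14n$ levels below $n/5$ are inactive. So there is a clean active level $j\in[n/50,n/5]$.

Let $k_0$ be the power of two with $1000k_0\le j<2000k_0$. The exact pair $(8k_0,8k_0)$ is usable, so Proposition 16 gives $U_{488k_0}>A^{480}U_{8k_0}$. By pigeonholing, there is a coarse pair $(i,k_0)$ with $i\le488k_0$. With $k=k_0$, it satisfies
$$120k\le j-i\le2000k. \tag{5}$$

Now let $(i,k)$ be any coarse pair satisfying (5), with $k>k_1$ a power of two. It is usable because $j$ is clean. Proposition 16 and pigeonholing give $i'\in(i,i+60k]$ with $U_{i'}\ge AU_{i'-k/2}$.

- If $j-i'\le1000k$, replace $(i,k)$ by $(i',k/2)$.
- Otherwise, replace $(i,k)$ by $(i',k)$.

The new pair is coarse and satisfies (5). Since $i$ increases strictly and stays below $j$, we eventually reach $k=k_1$. Monotonicity of $U$ then gives $U_j\ge AU_{j-k_2}$.

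Thus $(j,k_2)$ is coarse, $j$ is active, and all levels within $m$ of $j$ are good. This contradicts Proposition 17. Proposition 5 and Theorem 1 follow. ∎

## 8. Proofs of Theorems 2 and 3

We return to the untruncated weights. Constants may now depend on the data of the theorems. By Lemma 4 with $B=N^{1/20}$, with probability at least $1-e^{-N^{1/30}}$,
$$|G(z,z+(T,x))-Tg(x/T)|\le N^{3/5} \tag{6}$$
for all pairs of points in $[-3N,3N]^2$ joined by a path. The same bound holds for $f_T(x)$. As before, $I(u)=g(v)+b(u-v)-g(u)$.

**Proof of Theorem 2.** We follow the method of [NP]. Put $v=x/N$. If (6) holds and a geodesic passes through $(t,y)$ with $t>0$, then $tI(y/t)\le3N^{3/5}$. Theorem 1 gives $|y-vt|\le CN^{1-2/(5\kappa)}$. This proves assertion 1.

Choose $s_1<s_2$ with $\max_Kg<s_1$ and $\mathbb P(\omega_0\ge s_2)>0$. Since $\mathbb E\omega_0\le g$, we also have $\mathbb P(\omega_0\le s_1)>0$. Let $p_z$ be the probability that the leftmost geodesic collects the weight at $z$ and that $\omega_z\le s_1$.

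The sum of $(s_1-\omega_z)^+$ along the geodesic has mean at least $N(s_1-g(v))$. Moreover,
$$(s_1-\omega_z)^+\le(|s_1|+B)\mathbf 1\{\omega_z\le s_1\}+(|\omega_z|-B)^+ .$$
Lemma 4(2), with a large fixed $B$, gives $\sum_zp_z\ge cN$. By the first part, this remains true when the sum is restricted to a tube of $CN^{2-2/(5\kappa)}$ sites.

The function $\varphi_z(s)=\mathbb E[G\mid\omega_z=s]$ is nondecreasing. A vertex on a geodesic stays on a geodesic when its weight is raised, so $\varphi_z(s_2)-\varphi_z(s_1)\ge(s_2-s_1)p_z$. Orthogonality and Cauchy–Schwarz give
$$\operatorname{Var}G\ge\sum_z\operatorname{Var}\varphi_z(\omega_z)\ge c\sum_zp_z^2\ge cN^{2/(5\kappa)} .\qquad∎$$

**Proof of Theorem 3.** We use the sandwiching argument of [CP, BF]. Write $z=(T+1,x)$. Put $\alpha=a/(2\kappa)$ and $r=\lceil N^{1-\alpha}\rceil$.

Suppose (6) holds, $h$ is admissible, and an $h$-geodesic to $z$ starts at $(0,y)$. Comparison with the starting point $(0,x_0)$ gives $I((x-y)/(T+1))\le CN^{-a}$. By Theorem 1, $|y|\le r$ for large $N$.

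Let $z'=(T,x)$, $z''=(T,x-1)$ and $D_y=G((0,y),z')-G((0,y),z'')$. The last step from $(0,y)$ to $z$ is decided by the sign of $D_y+\omega_{z'}-\omega_{z''}$. By path crossing, $D_y$ is nondecreasing in $y$. So, when (6) holds, $z$ can be ambiguous only if
$$\omega_{z''}-\omega_{z'}\in[D_{-r},D_r].$$
These two weights are independent of $D_{\pm r}$ and have a bounded density. This event therefore has probability at most $C\,\mathbb E(D_r-D_{-r})$.

Now $\mathbb ED_y=f_T(x-y)-f_T(x-y-1)$. By concavity of $f_T$ and the bound (6) for $f_T$,
$$\mathbb ED_r\le\frac{f_T(x-r)-f_T(x-2r)}r\le g'(v-3N^{-\alpha})+2N^{-\alpha}.$$
Likewise $\mathbb ED_{-r}\ge g'(v+3N^{-\alpha})-2N^{-\alpha}$. This proves the stated bound.

The bound tends to zero because $g'$ is continuous. It is $O(N^{-\alpha})$ wherever the monotone function $g'$ is differentiable, hence for almost every $v$. A union bound over the box finishes the proof. ∎

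## References

[A] K. S. Alexander, Approximation of subadditive functions and convergence rates in limiting-shape results, *Ann. Probab.* 25 (1997).

[BC] E. Bates and S. Chatterjee, Fluctuation lower bounds in planar random growth models, *Ann. Inst. H. Poincaré Probab. Statist.* 56 (2020).

[BF] O. Busani and P. L. Ferrari, Universality of the geodesic tree in last passage percolation, *Ann. Probab.* 50 (2022).

[CP] E. Cator and L. P. R. Pimentel, On the local fluctuations of last-passage percolation models, *Stochastic Process. Appl.* 125 (2015).

[DL] R. Durrett and T. M. Liggett, The shape of the limit set in Richardson's growth model, *Ann. Probab.* 9 (1981).

[J] P. W. Jones, Rectifiable sets and the traveling salesman problem, *Invent. Math.* 102 (1990).

[JRS1] C. Janjigian, F. Rassoul-Agha and T. Seppäläinen, Differentiability of the shape function in the planar corner growth model, arXiv:2611.33433.

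[JRS2] C. Janjigian, F. Rassoul-Agha and T. Seppäläinen, Geodesics with a common direction in the planar corner growth model, arXiv:2612.13572.

[M] J. B. Martin, Limiting shape for directed percolation models, *Ann. Probab.* 32 (2004).

[N] C. M. Newman, A surface view of first-passage percolation, *Proc. ICM Zürich 1994*, Birkhäuser (1995).

[NP] C. M. Newman and M. S. T. Piza, Divergence of shape fluctuations in two dimensions, *Ann. Probab.* 23 (1995).

[O] OpenAI, Strict convexity and differentiability of the planar exponential first-passage limit shape, preprint (2026), github.com/openai/math.

[T] M. Talagrand, Transportation cost for Gaussian and other product measures, *Geom. Funct. Anal.* 6 (1996).
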